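\documentclass[reqno,12pt]{amsart}

\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage{hyperref}
\hypersetup{colorlinks=false,pdfborder={0 0 0}}
\usepackage[margin=1.3in]{geometry}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\h}{\mathbf{h}}
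\newcommand{\bb}{\mathbf{b}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\title{The least prime point on a hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F \in \ZZ[x_1,\ldots,x_n]$ be a form of degree $d \geq 2$ whose singular locus has codimension at least $10d2^d$. We prove an analogue of Linnik's theorem for the equation $F(\x)=0$: under the usual local conditions, it has a solution in primes bounded by a fixed power of the height of $F$. Congruence and size conditions may also be imposed at polynomial cost. In even degree $d\geq4$ the exponent has to grow exponentially with $n$, but only because of the local densities.
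\end{abstract}

\maketitle
\thispagestyle{empty}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F \in \ZZ[x_1,\ldots,x_n]$ be a form of degree $d\geq 2$. We write $\|F\|$ for the largest modulus of its coefficients and $V_F^*\subseteq\mathbb{A}^n_\CC$ for the variety $\nabla F=\mathbf 0$. A zero of $F$ with prime coordinates will be called a \emph{prime point}. Cook and Magyar~\cite{cook} showed that prime points exist under the usual local conditions once $n-\dim V_F^*$ is large in terms of $d$. Yamagishi~\cite{yamagishi} and Liu and Zhao~\cite{liuzhao} brought the threshold down to $4^d$ times a polynomial in $d$. For smooth hypersurfaces with $d\geq4$, Diao and Yamagishi~\cite{DY} recently reached $n\geq 24d^42^d$. Quadratic forms need far fewer variables~\cite{zhao,green}. In all of these works $F$ is fixed, and no bound is obtained for the first prime point.

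For integer zeros, bounds that are polynomial in $\|F\|$ are due to Cassels~\cite{cassels} for quadratic forms, to Browning, Dietmann and Elliott~\cite{BDE} for cubic forms, and to van Ittersum~\cite{ittersum} for nonsingular systems in the range of Birch's theorem~\cite{birch}. For primes, the prototype is Linnik's bound for the least prime in an arithmetic progression. The question for equations goes back to Baker~\cite{baker}, and Liu and Tsang~\cite{LT1,LT2} obtained polynomial bounds for linear equations in three primes and for diagonal quadratic equations in five. As far as we know, such bounds have been confined to additive equations. We prove one for general hypersurfaces, which may be singular.

\begin{theorem}\label{t:main}
Given $n$ and $d\geq2$, there is a constant $C=C(n,d)$ with the following property. Let $F\in\ZZ[x_1,\ldots,x_n]$ be a form of degree $d$ such that
\begin{equation}\label{rank}
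n-\dim V_F^*\geq 10\,d\,2^d.
\end{equation}
Let $M\in\NN$ and $\bb\in\ZZ^n$, and let $\cB\subseteq(0,1)^n$ be a product of open intervals with endpoints in $M^{-1}\ZZ$. Assume that $F$ has a nonsingular zero in $\cB$, and a nonsingular zero in $(\ZZ_p^\times)^n\cap(\bb+M\ZZ_p^n)$ for each prime $p$. Then, for every integer
$$
P\geq (2M\|F\|)^{C},
$$
there is a prime point $\x\in P\cB$ with $\x\equiv\bb \pmod M$.
\end{theorem}

In particular, on taking $M=1$, the least prime point is at most a fixed power of $2\|F\|$. For $d\geq3$, condition \eqref{rank} is also weaker than the conditions in \cite{yamagishi,liuzhao,DY}. The next two results show where the dependence of the exponent on $n$ comes from. Let $\fc=\fc(F;M,\bb,\cB)$ be the product of the singular series and the singular integral, defined in Section~\ref{s:prelim}.

\begin{theorem}\label{t:global}
There is an absolute constant $C_0$ such that, under the hypotheses of Theorem~\ref{t:main}, we have $\fc>0$, and the conclusion of that theorem holds for every integer
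$$
P\geq C_1(n,d)\bigl(M+\|F\|^2/\fc\bigr)^{C_0d^2}.
$$
\end{theorem}

\begin{theorem}\label{t:lower}
For even $d\geq4$ and large $n$, any exponent which is admissible in Theorem~\ref{t:main} for $M=1$ satisfies $C(n,d)\gg_d (d/2)^n$.
\end{theorem}

Our treatment of the minor arcs starts from two ideas. Liu and Zhao showed that a small saving in a few of the variables suffices, and Diao and Yamagishi drew this saving from Vinogradov's mean value theorem. We replace the mean value estimate of \cite{liuzhao} by an almost orthogonality argument of Cotlar--Stein type. As in the repulsion principle of Rydin Myerson~\cite{RM}, Weyl's inequality is applied to the difference of two frequencies. The resulting bound holds for arbitrary bounded weights, is linear in $\|F\|$, and loses no factor $P^\ve$.

On the major arcs the main term can be smaller than $P^{n-d}$ by a large power of $\|F\|$, so the Siegel--Walfisz theorem is of no use. Following Gallagher~\cite{gallagher}, Montgomery and Vaughan~\cite{MV}, and Liu and Tsang, we use a log-free zero density estimate. We keep all the zeros in the main term, which is then the integral of a positive function against the local densities. Finally, we bound those densities from below. A singular form has no nonzero discriminant to which one can appeal, and we use resolution of singularities instead.

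We make no progress on the exponential growth of \eqref{rank} in $d$. For integer zeros of a fixed form, Diao and Wurzinger~\cite{DW} need only $n-\dim V_F^*\geq 2^{d+1}-3$. Our proof uses Siegel's theorem and a compactness argument, so it does not give a value for $C(n,d)$. We also leave open the case of systems, for which see Liu and Xie~\cite{liuxie}. Throughout, $\ve>0$ is arbitrarily small and $e(x)=e^{2\pi i x}$. Implied constants may depend on $n$, $d$ and $\ve$, but \emph{never on $F$, $M$, $\bb$ or $\cB$}.

\section{Preliminaries}\label{s:prelim}

For a form $G$ of degree $d$ in $m$ variables, put $B(G)=m-\dim V_G^*$. This does not change if we adjoin variables which do not occur in $G$. The following facts are standard (compare \cite[Lemma~3.1]{yamagishi}), and they hold over any algebraically closed field.

\begin{lemma}\label{l:rank}
We have $B(G_1+G_2)\leq B(G_1)+B(G_2)$. If $G'$ arises from $G$ by setting $r$ variables equal to zero, then $B(G)-2r\leq B(G')\leq B(G)$.
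\end{lemma}

\begin{proof}
Codimension is subadditive under intersections of cones. The first claim follows because $V^*_{G_1+G_2}\supseteq V^*_{G_1}\cap V^*_{G_2}$. For the second, the intersection of $V_G^*$ with the coordinate subspace is cut out of $V_G^*$ by $r$ forms, and it is also cut out of $V_{G'}^*$ by $r$ forms. Hence $|\dim V_G^*-\dim V_{G'}^*|\leq r$.
\end{proof}

From now on $F$ satisfies \eqref{rank}, $H=\|F\|$, and $P$ is a large integer. We put
$$
T=P^{\vartheta},\qquad Q=T^{1/6},\qquad \varrho=\frac1{4d^2},\qquad \delta=\frac{\vartheta}{121d^2},
$$
where $0<\vartheta\leq1/100$ is the absolute constant given by the next lemma. Let $\mathcal Z$ be the multiset of pairs $(\chi,\rho)$, where $\chi$ is a primitive Dirichlet character of conductor at most $T$, and $\rho=\beta+i\gamma$ is a zero of $L(s,\chi)$ with $0<\beta<1$ and $|\gamma|\leq T$.

\begin{lemma}\label{l:zeros}
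If $\vartheta$ is small enough, then
$$
1-\sum_{(\chi,\rho)\in\mathcal Z}x^{\beta-1}\gg P^{-\ve}\qquad (x\geq P^{1/2}).
$$
\end{lemma}

\begin{proof}
By \cite[\S6, Th\'eor\`eme~14]{bombieri}, there are absolute positive constants $c_1\leq1$, $c_2$, $c_3$ with the following properties. At most one member of $\mathcal Z$ has $\beta>\sigma_0=1-c_1/\log T$, and such an exceptional zero $\beta_1$ is real and belongs to a real character. Put $\xi=(1-\beta_1)\log T\leq1$ if it exists, and $\xi=1$ otherwise. Then at most $c_3\xi T^{c_2(1-\sigma)}$ of the other zeros have $\beta\geq\sigma$.

If $\vartheta\leq1/(4c_2)$, then $T^{c_2}\leq x^{1/2}$, so the other zeros contribute at most
$$
c_3\xi\log x\int_{-\infty}^{\sigma_0}x^{(\sigma-1)/2}\d\sigma\leq 2c_3\xi\exp\bigl(-c_1/(4\vartheta)\bigr).
$$
This is at most $\xi/4$ for small $\vartheta$. An exceptional zero contributes at most $T^{\beta_1-1}=\exp(-\xi)\leq1-\xi/2$. The quantity in the lemma is therefore at least $\xi/4$, and $\xi\gg P^{-\ve}$ by Siegel's theorem.
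\end{proof}

Let $\UU=\prod_p\ZZ_p^\times$, with its Haar probability measure. We regard Dirichlet characters as characters of $\UU$, and we define
$$
\Theta(u,x)=1-\sum_{(\chi,\rho)\in\mathcal Z}\overline{\chi}(u)\,x^{\rho-1}.
$$
This function is real, since $\mathcal Z$ is closed under conjugation. By Lemma~\ref{l:zeros},
\begin{equation}\label{Theta}
P^{-\ve}\ll\Theta(u,x)\leq2\qquad(u\in\UU,\ x\geq P^{1/2}).
\end{equation}
For a bounded measurable function $\Psi$ on $\UU^n\times(0,1)^n$, let
$$
\widehat\Psi(a/q,\tau)=\iint\Psi(\uu,\bt)\,e\Bigl(\frac{aF(\uu)}q+\tau F(\bt)\Bigr)\d\uu\d\bt
$$
and
$$
\cI(\Psi)=\sum_{a/q\in\QQ/\ZZ}\int_\RR\widehat\Psi(a/q,\tau)\d\tau,
$$
where fractions are taken in lowest terms. We need three such functions. Let $\Psi_0$ be the indicator function of the conditions $\uu\equiv\bb\pmod M$ and $\bt\in\cB$. Let $\Psi_1$ be the same with the further condition $\min_i t_i>P^{-1/2}$, and let
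$$
\Psi_2(\uu,\bt)=\Psi_1(\uu,\bt)\prod_{i=1}^n\Theta(u_i,Pt_i).
$$
Lemma~\ref{l:tail} will show that each $\cI(\Psi_j)$ converges absolutely. The product of the singular series and the singular integral is $\fc=\cI(\Psi_0)$.

Put $\Lambda^*(x)=\log x$ if $x$ is a prime exceeding $P^{1/2}$, and $\Lambda^*(x)=0$ otherwise. Define
$$
S(\alpha)=\sum_{\substack{\x\in P\cB\cap\ZZ^n\\ \x\equiv\bb\ (\mathrm{mod}\ M)}}\Lambda^*(x_1)\cdots\Lambda^*(x_n)\,e(\alpha F(\x)).
$$
Then $N^*(P)=\int_{\RR/\ZZ}S(\alpha)\d\alpha$ is a weighted count of the prime points that we seek. Our main analytic result is the following explicit formula.

\begin{theorem}\label{t:explicit}
Suppose that \eqref{rank} holds and that $M\leq P^\delta$. Then
\begin{equation}\label{explicit}
N^*(P)=\cI(\Psi_2)P^{n-d}+O\bigl(H^2P^{n-d-\delta}\bigr).
\end{equation}
Moreover $0\leq\fc\ll H^2$, and
\begin{equation}\label{compare}
\cI(\Psi_2)\gg P^{-\ve}\cI(\Psi_1)\geq0,\qquad \cI(\Psi_1)=\fc+O\bigl(H^2P^{-\delta}\bigr).
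\end{equation}
\end{theorem}

For $L\geq1$, let $\fM(L)$ be the set of $\alpha\in\RR/\ZZ$ within distance $LP^{-d}$ of a fraction with denominator at most $L$. If $c$ is an integer with $0<|c|\leq L$, then
\begin{equation}\label{dilate}
\alpha\notin\fM(L)\quad\Longrightarrow\quad c\alpha\notin\fM(L/|c|).
\end{equation}
We write $\EE$ for an average in which every coordinate runs over $[1,P]\cap\ZZ$. For real $\alpha$, the symbol $\|\alpha\|$ is the distance to the nearest integer.

\section{Weyl sums}\label{s:weyl}

\subsection{Forms in many variables}
For a form $G$ of degree $d$ in $m$ variables, let
$$
W_G(\alpha)=\sup_{G_0}\bigl|\EE_{\x}\,e(\alpha G(\x)+G_0(\x))\bigr|,
$$
where $G_0$ runs over all real polynomials of degree less than $d$. The next lemma is Birch's argument \cite[\S\S2--4]{birch}. We repeat it because we need the dependence on the height, and because we cannot afford to lose a logarithm.

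\begin{lemma}\label{l:birch}
Let $G$ be an integral form of degree $d$ in $m$ variables with $\|G\|\leq H$, and suppose that $sB(G)>(d-1)2^d$. Then
$$
\int_{\RR/\ZZ}W_G(\alpha)^s\d\alpha\ll_{m,s}HP^{-d}.
$$
\end{lemma}

\begin{proof}
For $\h=(\h_1,\ldots,\h_{d-1})\in\ZZ^{(d-1)m}$, put $\Gamma_j(\h)=\partial_{\h_1}\cdots\partial_{\h_{d-1}}\partial_jG$. Let $\mathcal N(U,\eta)$ count the $\h$ with $|\h|_\infty<U$ and $\|\alpha\Gamma_j(\h)\|<\eta$ for all $j$. After $d-1$ differences, $G_0$ becomes constant. Weyl differencing, followed by H\"older's inequality with a fixed exponent $\nu>1$, therefore gives
$$
W_G(\alpha)^{\nu2^{d-1}}\ll P^{-(d-1)m}\sum_{|\h|_\infty<P}\ \prod_{j=1}^m\min\Bigl(1,\frac1{P\|\alpha\Gamma_j(\h)\|}\Bigr)^{\nu}.
$$
Fix $\h_1,\ldots,\h_{d-2}$, and cut $(\RR/\ZZ)^m$ into half-open cubes of side $1/(2P)$. By linearity, the number of $\h_{d-1}$ with $(\alpha\Gamma_j(\h))_j$ in a given cube is at most the number counted by $\mathcal N(2P,1/(2P))$. Since $\nu>1$, the suprema of the product over the cubes have bounded sum. Hence
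$$
W_G(\alpha)^{\nu2^{d-1}}\ll P^{-(d-1)m}\mathcal N\bigl(2P,1/(2P)\bigr)\ll U^{-(d-1)m}\mathcal N\bigl(U,U^{d-1}P^{-d}\bigr)
$$
for $1\leq U\leq P$. The last step consists of $d-1$ applications of Davenport's shrinking lemma \cite[Lemma~12.6]{davenport}, whose implied constant depends only on $m$.

Put $L=U^{d-1}$. We have $|\Gamma_j(\h)|\leq C'HL$ for $|\h|_\infty<U$, where $C'=C'(m,d)\geq1$. Let $\mathfrak N(L)$ be the set of $\alpha$ with $\|q\alpha\|\leq LP^{-d}$ for some $1\leq q\leq C'HL$. It has measure $O(HL^2P^{-d})$. If $\alpha\notin\mathfrak N(L)$, then every $\h$ counted above lies on the cone $\Gamma_1=\cdots=\Gamma_m=0$. This cone meets the diagonal in a copy of $V_G^*$, so its codimension is at least $B(G)$. Its degree is bounded in terms of $m$ and $d$, so it contains $O(U^{(d-1)m-B(G)})$ of our points. Thus
$$
W_G(\alpha)^s\ll L^{-\sigma}\quad(\alpha\notin\mathfrak N(L)),\qquad\text{where}\quad \sigma=\frac{sB(G)}{\nu(d-1)2^{d-1}}.
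$$
We choose $\nu$ so that $\sigma>2$. By Dirichlet's theorem $\mathfrak N(P^{d/2})$ is the whole circle, and $P^{d/2}\leq P^{d-1}$. The lemma follows on summing over dyadic $L$.
\end{proof}

\subsection{Integers and primes}

\begin{lemma}\label{l:primes}
Let $1\leq L\leq P^{1/10}$, and let $\phi\in\RR[x]$ have degree $d$ and leading coefficient $\theta\notin\fM(L)$. For every interval $I\subseteq[1,P]$ we have
$$
\sum_{x\in I}e(\phi(x))\ll P^{1+\ve}L^{-4\varrho},\qquad
\sum_{x\in I}\Lambda^*(x)e(\phi(x))\ll P^{1+\ve}L^{-\varrho},
$$
uniformly in the other coefficients of $\phi$.
\end{lemma}

\begin{proof}
Choose $a/q$ with $q\leq P^d/L$ and $|q\theta-a|\leq LP^{-d}$. Then $q>L$. For $I=[1,P]$, the first sum is
$$
\ll P^{1+\ve}\bigl(q^{-1}+P^{-1}+qP^{-d}\bigr)^{\frac1{d(d-1)}},
$$
by Weyl's inequality if $d=2$ and by \cite[Theorem~5]{bourgain} if $d\geq3$. This bound is uniform in the linear coefficient, so it extends to subintervals by completion.

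For the second sum we use the following estimate. If $1\leq Y\leq X^{1/4}$ and no $q\leq Y$ satisfies $\|q\theta\|\leq YX^{-d}$, then
$$
\sum_{X/2<x\leq X}\Lambda(x)e(\phi(x))\ll X^{1+\ve}Y^{-\frac1{2d(d-1)}}.
$$
For $d\geq3$ this is \cite[Lemma~3.4]{DY}, and for $d=2$ it follows from \cite[Theorem~1]{harman}. We may assume that $I$ begins at $1$, and we may replace $\Lambda^*$ by $\Lambda$ at a cost of $O(P^{1/2})$. The terms with $x\leq PL^{-1/(2d)}$ contribute $O(PL^{-1/(2d)})$. The others are covered by dyadic intervals with $PL^{-1/(2d)}\leq X\leq P$. On each of these we can take $Y=L^{1/2}$, because $YX^{-d}\leq LP^{-d}$.
\end{proof}

\subsection{Sums and integrals twisted by characters}

\begin{lemma}\label{l:twist}
\textup{(i)} Let $\phi\in\ZZ[x]$ have degree $d$ and leading coefficient $c$. Let $\gcd(a,q)=1$, and let $\chi$ be any Dirichlet character. Then
$$
\Bigl|\frac1q\sum_{x=1}^qe\Bigl(\frac{a\phi(x)}q\Bigr)\Bigr|+\Bigl|\int_\UU\chi(u)\,e\Bigl(\frac{a\phi(u)}q\Bigr)\d u\Bigr|\ll q^\ve\Bigl(\frac{|c|}q\Bigr)^{\frac1{d+1}}.
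$$
\textup{(ii)} Let $\phi\in\RR[t]$ have degree $d$ and leading coefficient $\tau$. Let $\gamma\in\RR$, and let $\omega:J\to[0,1]$ be monotone on an interval $J\subseteq(0,1]$. Then
$$
\int_J\omega(t)\,t^{i\gamma}e(\phi(t))\d t\ll|\tau|^{-\frac1{d+1}}.
$$
\end{lemma}

\begin{proof}
(i) The first term is covered by Hua's estimate \cite[Theorem~7.1]{vaughan}. The integral is a product of local factors, each of modulus at most $1$. Let $p^k\,\|\,q$, and write $\phi-\phi(0)=p^j\phi_1$ with $\phi_1\not\equiv0\pmod p$, so that $p^j\mid c$. If $k>j$, then the factor at $p$ vanishes unless the $p$-part of $\chi$ is defined modulo $p^{k-j}$. Cochrane and Zheng~\cite{CZ} proved that a mixed character sum modulo $p^l$, whose phase has degree at most $d$ and is nonconstant as a polynomial modulo $p$, has modulus at most $4dp^{l(1-1/(d+1))}$. The factor at $p$ is therefore at most $8dp^{-(k-j)/(d+1)}$, and (i) follows.

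(ii) By the second mean value theorem we may take $\omega=1$. The derivative of the phase is $\psi(t)/t$, where $\psi(t)=\gamma/(2\pi)+t\phi'(t)$ has degree $d$ and leading coefficient $d\tau$. The set where $|\psi|\leq Y$ has measure $O((Y/|\tau|)^{1/d})$. The rest of $J$ consists of $O(1)$ intervals on which $\psi(t)/t$ is monotone and exceeds $Y$ in modulus. Each of them contributes $O(1/Y)$. Now take $Y=|\tau|^{1/(d+1)}$.
\end{proof}

\section{The minor arcs}

In this section $P$ is any positive integer, and $\lambda_1,\ldots,\lambda_n$ are arbitrary complex functions on $[1,P]\cap\ZZ$ of modulus at most $1$. We put
$$
S_\lambda(\alpha)=\EE_\x\,\lambda_1(x_1)\cdots\lambda_n(x_n)\,e(\alpha F(\x)).
$$
Let $C_2=C_2(n,d)$ be a large constant. Let $\mathcal P$ be the set of polynomials $\phi=\sum_jc_jx^j\in\ZZ[x]$ of degree exactly $d$ with $|c_j|\leq C_2HP^{d-j}$ for all $j$. For a function $\mu$ of one variable, define
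$$
E(\alpha;\mu)=\max_{\phi\in\mathcal P}\ \max_{I}\ \frac1P\Bigl|\sum_{x\in I}\mu(x)e(\alpha\phi(x))\Bigr|,
$$
where $I$ runs over the subintervals of $[1,P]$.

\begin{theorem}\label{t:minor}
Suppose that \eqref{rank} holds. For every measurable $\fa\subseteq\RR/\ZZ$ we have
$$
\int_\fa|S_\lambda(\alpha)|\d\alpha\ll HP^{-d}\sup_{\alpha\in\fa}\Bigl(E(\alpha;1)^{1/4}+\max_iE(\alpha;\lambda_i)\Bigr)^{1/5}.
$$
\end{theorem}

For a block $\y$ of variables, we write $\lambda(\y)$ for the product of the corresponding weights. Given a real function $\Phi(\y,\z)$, put
$$
\square\Phi=\Phi(\y,\z)-\Phi(\y',\z)-\Phi(\y,\z')+\Phi(\y',\z').
$$
Two applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{box}
\bigl|\EE_{\y,\z}\,\lambda(\y)\lambda(\z)e(\Phi(\y,\z))\bigr|^4\leq\EE_{\y,\y',\z,\z'}\,e(\square\Phi).
\end{equation}
We first show that a saving in any small block of variables survives integration.

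\begin{proposition}\label{p:mean}
Suppose that \eqref{rank} holds. Split the variables as $\x=(\mathbf v,\w)$, where $\w$ has at most $d$ coordinates, and let
$$
\cE_\alpha(\mathbf v)=\EE_\w\,\lambda(\w)e(\alpha F(\mathbf v,\w)),\qquad \eta=\sup_{\alpha\in\fa}\max_{\mathbf v}|\cE_\alpha(\mathbf v)|,
$$
where the coordinates of $\mathbf v$ lie in $[1,P]\cap\ZZ$. Then
$$
\int_\fa|S_\lambda(\alpha)|\d\alpha\ll HP^{-d}\eta^{1/5}.
$$
\end{proposition}

\begin{proof}
Put $\kappa=(d-1)2^d$. By Lemma~\ref{l:rank}, the form $F(\mathbf v,\mathbf 0)$ has $B\geq10d2^d-2d\geq10\kappa+3$. Given a splitting $\mathbf v=(\y,\z)$, write
$$
F(\y,\z,\mathbf 0)=f(\y)+g(\y,\z)+h(\z),\qquad g(\y,\mathbf 0)=g(\mathbf 0,\z)=0.
$$
Start with $\y$ empty, and move variables into it one at a time. Each step increases $B(f)$ by at most $2$, so we can arrange that
$$
\tfrac52\kappa<B(f)\leq\tfrac52\kappa+2.
$$
Then $B(g)+B(h)>\frac{15}2\kappa$ by Lemma~\ref{l:rank}. Hence $B(g)>5\kappa$ or $B(h)>\frac52\kappa$.

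Suppose first that $B(g)>5\kappa$. For fixed $\w$, the part of degree $d$ of $\square F(\cdot,\cdot,\w)$ is $\square g$. This form has height at most $H$, and it reduces to $g$ when $\y'$ and $\z'$ vanish, so $B(\square g)>5\kappa$. By \eqref{box},
$$
|S_\lambda(\alpha)|\leq\min\bigl(\eta,W_{\square g}(\alpha)^{1/4}\bigr)\leq\eta^{1/5}W_{\square g}(\alpha)^{1/5}\qquad(\alpha\in\fa),
$$
and Lemma~\ref{l:birch} completes the proof in this case.

Suppose now that $B(h)>\frac52\kappa$. Consider the operators
$$
(A_\alpha\psi)(\y)=\EE_\z\,\cE_\alpha(\y,\z)\psi(\z)\qquad(\alpha\in\fa)
$$
between the $L^2$ spaces of the uniform probability measures. The norm of an integral operator between such spaces is at most the maximum modulus of its kernel. In particular $\|A_\alpha\|\leq1$. The kernel of $A_\alpha^*A_\beta$ is
$$
\EE_\y\,\overline{\cE_\alpha(\y,\z)}\,\cE_\beta(\y,\z'),
$$
which is bounded by $\eta^2$. On the other hand, for fixed $\z,\z',\w,\w'$, the part of degree $d$ in $\y$ of $\beta F(\y,\z',\w')-\alpha F(\y,\z,\w)$ is $(\beta-\alpha)f(\y)$. So the kernel is also bounded by $W_f(\beta-\alpha)$. The same reasoning applies with $\y$ and $\z$ interchanged. Therefore
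$$
\|A_\alpha^*A_\beta\|^{1/2}\leq\eta^{1/5}W_f(\beta-\alpha)^{2/5},\qquad
\|A_\alpha A_\beta^*\|^{1/2}\leq\eta^{1/5}W_h(\alpha-\beta)^{2/5}.
$$
By Lemma~\ref{l:birch}, there is a number $\mathcal A\ll HP^{-d}\eta^{1/5}$ which bounds the integrals over $\beta\in\fa$ of both left-hand sides, for every $\alpha\in\fa$.

We finish with the argument of Cotlar and Stein \cite[Chapter~VII]{stein}. Choose a measurable function $\zeta$ of modulus $1$ with $\zeta S_\lambda=|S_\lambda|$, and let $A=\int_\fa\zeta(\alpha)A_\alpha\d\alpha$. Then $\int_\fa|S_\lambda|\leq\|A\|$. For $k\in\NN$ we have
$$
\|A\|^{2k}=\|(A^*A)^k\|\leq\int_{\fa^{2k}}\bigl\|A_{\alpha_1}^*A_{\alpha_2}\cdots A_{\alpha_{2k-1}}^*A_{\alpha_{2k}}\bigr\|\d\boldsymbol\alpha.
$$
Group the factors in consecutive pairs, starting once with the first factor and once with the second, and take the geometric mean of the two bounds. This shows that the integrand is at most
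$$
\|A_{\alpha_1}^*A_{\alpha_2}\|^{1/2}\|A_{\alpha_2}A_{\alpha_3}^*\|^{1/2}\cdots\|A_{\alpha_{2k-1}}^*A_{\alpha_{2k}}\|^{1/2}.
$$
Integrating over $\alpha_{2k},\ldots,\alpha_1$ in turn gives $\|A\|^{2k}\leq\mathcal A^{2k-1}$. On letting $k\to\infty$, we obtain $\|A\|\leq\mathcal A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:minor}]
Choose any monomial occurring in $F$, and let $\w=(w_1,\ldots,w_r)$ be the variables that divide it, so that $1\leq r\leq d$. We bound $\cE_\alpha(\mathbf v)$ and apply Proposition~\ref{p:mean}. If $r=1$, say $w_1=x_i$, then $F(\mathbf v,\cdot)\in\mathcal P$, and so $|\cE_\alpha(\mathbf v)|\leq E(\alpha;\lambda_i)$.

If $r\geq2$, we apply \eqref{box} to the blocks $w_1$ and $(w_2,\ldots,w_r)$. This gives
$$
|\cE_\alpha(\mathbf v)|^4\leq\EE\,e\bigl(\alpha\,\square F(\mathbf v,\cdot)\bigr),
$$
which is an unweighted average in $2r$ variables. The part of degree $d$ of $\square F(\mathbf v,\cdot)$ is $\square F(\mathbf 0,\cdot)$. It contains the chosen monomial, so it is nonzero at some $\mathbf k\in\{1,\ldots,d+1\}^{2r}$. Partition the integer points of $[1,P]^{2r}$ into $O(P^{2r-1})$ maximal progressions $\{\mathbf m+x\mathbf k:1\leq x\leq X\}$. Here $X\leq P$ and $|\mathbf m|_\infty\ll P$. On each progression, $\square F(\mathbf v,\cdot)$ is a polynomial in $x$ which belongs to $\mathcal P$, provided that $C_2$ is large enough. Hence $|\cE_\alpha(\mathbf v)|^4\ll E(\alpha;1)$.
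\end{proof}

We apply the theorem to $S(\alpha)$. Let $\lambda_i$ be $\Lambda^*/\log P$, restricted to the relevant interval and residue class. The residue class can be detected by additive characters, which alter only the linear term of the phase. If $\alpha\notin\fM(Q)$, then \eqref{dilate} and Lemma~\ref{l:primes} give
$$
E(\alpha;1)^{1/4}+E(\alpha;\lambda_i)\ll P^\ve(H/Q)^{\varrho},
$$
this bound being trivial when $Q<C_2H$. Consequently
\begin{equation}\label{minor}
\int_{(\RR/\ZZ)\setminus\fM(Q)}|S(\alpha)|\d\alpha\ll H^2P^{n-d+\ve}Q^{-\varrho/5}.
\end{equation}

\section{The major arcs}

Since Theorem~\ref{t:minor} has no factor $P^\ve$, we can let the size of the box tend to infinity in it. This controls the tails of the singular series and integral, even after twisting by characters.

\begin{lemma}\label{l:tail}
For $\Psi\in\{\Psi_0,\Psi_1,\Psi_2\}$ and $R\geq1$ we have
$$
\sum_{a/q\in\QQ/\ZZ}\ \int_{\max(q,|\tau|)>R}|\widehat\Psi(a/q,\tau)|\d\tau\ll H^2R^{-\varrho/5}.
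$$
\end{lemma}

\begin{proof}
Expand the congruence conditions in Dirichlet characters modulo $M$. In the case of $\Psi_2$, write also
$$
(Pt)^{\rho-1}=P^{(\beta-1)/2+i\gamma}\,(P^{1/2}t)^{\beta-1}\,t^{i\gamma},
$$
and note that $\sum_{\mathcal Z}P^{(\beta-1)/2}\leq1$ by Lemma~\ref{l:zeros}. We see that $\Psi$ is a linear combination, with coefficients of total modulus at most $2^n$, of functions
$$
\prod_{j=1}^n\chi_j(u_j)\,\omega_j(t_j)\,t_j^{i\gamma_j}.
$$
Here $\omega_j$ takes values in $[0,1]$, is monotone on an interval and vanishes outside it. We may thus assume that $\Psi$ is one such product. It is also enough to treat the shell $\mathcal R$ defined by $R<\max(q,|\tau|)\leq2R$.

If some $\chi_j$ has conductor greater than $2R$, then $\widehat\Psi$ vanishes on $\mathcal R$. Otherwise we regard each $\chi_j$ as a Dirichlet character modulo $D=\lfloor2R\rfloor!$. We apply Theorem~\ref{t:minor} with a large integer $X$ in place of $P$, and with
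$$
\lambda_j(x)=\chi_j(x)\,\omega_j(x/X)\,(x/X)^{i\gamma_j},\qquad
\fa=\{a/q+\tau X^{-d}:(a/q,\tau)\in\mathcal R\}.
$$
Let $X\to\infty$ with everything else fixed. The arcs around distinct fractions are eventually disjoint. On splitting into residue classes modulo $D$ we obtain Riemann sums, and so
$$
S_\lambda(a/q+\tau X^{-d})\longrightarrow\bigl(\varphi(D)/D\bigr)^n\,\widehat\Psi(a/q,\tau)
$$
uniformly on $\mathcal R$. Note that $D/\varphi(D)\ll\log2R$.

Next, for $\phi\in\mathcal P$, the polynomial $\phi^*(t)=X^{-d}\phi(Xt)$ has coefficients $O(H)$, and its leading coefficient is a nonzero integer. Hence, uniformly for $\phi\in\mathcal P$, for $I\subseteq[1,X]$ and for $\alpha=a/q+\tau X^{-d}\in\fa$, the sum $X^{-1}\sum_{x\in I}\lambda_j(x)e(\alpha\phi(x))$ equals
$$
\frac{\varphi(D)}D\int_\UU\chi_j(u)\,e\Bigl(\frac{a\phi(u)}q\Bigr)\d u\ \int_{I/X}\omega_j(t)\,t^{i\gamma_j}e(\tau\phi^*(t))\d t+o(1).
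$$
The unweighted sum factorises in the same way, with a complete sum modulo $q$ as its first factor. All factors are at most $1$ in modulus. By Lemma~\ref{l:twist}, both $E(\alpha;1)$ and $E(\alpha;\lambda_j)$ are therefore $O(R^\ve(H/R)^{1/(d+1)})+o(1)$. Passing to the limit in Theorem~\ref{t:minor}, we find that $\mathcal R$ contributes
$$
\ll H^2R^{\ve-\frac1{20(d+1)}}\ll H^2R^{-\varrho/5},
$$
because $d+1<d^2$.
\end{proof}

Let $\Phi_N(v)=\int_{-N}^N(1-|\tau|/N)e(\tau v)\d\tau\geq0$ be the Fej\'er kernel. In the definition of $\cI(\Psi)$, restrict to $q\mid N!$ and insert the weight $\max(0,1-|\tau|/N)$. By Lemma~\ref{l:tail} and dominated convergence, we obtain
\begin{equation}\label{positive}
\cI(\Psi)=\lim_{N\to\infty}N!\iint_{F(\uu)\equiv0\ (\mathrm{mod}\ N!)}\Psi(\uu,\bt)\,\Phi_N(F(\bt))\d\uu\d\bt
\end{equation}
for every linear combination $\Psi$ of $\Psi_0,\Psi_1,\Psi_2$. In particular, $\cI(\Psi)\geq0$ whenever $\Psi\geq0$.

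\begin{proof}[Proof of Theorem~\ref{t:explicit}]
We recall the explicit formula \cite[Proposition~5.25]{IK}. If $\chi$ is primitive of conductor at most $T$ and $P^{1/2}\leq X\leq P$, then
$$
\sum_{x\leq X}\Lambda(x)\chi(x)=\mathbf 1_{\chi=1}X-\sum_{\rho:\,(\chi,\rho)\in\mathcal Z}\frac{X^\rho-1}\rho+O\bigl(P^{1+\ve}T^{-1}\bigr).
$$
The integral of $\overline\chi$ over a reduced class $b$ modulo $k$ in $\UU$ is $\overline\chi(b)/\varphi(k)$ if the conductor of $\chi$ divides $k$, and is zero otherwise. For $k\leq T$ and any $b$, it follows that
\begin{equation}\label{model}
\sum_{\substack{x\leq X\\x\equiv b\ (\mathrm{mod}\ k)}}\Lambda^*(x)=\int_{P^{1/2}}^X\int_{u\equiv b\ (\mathrm{mod}\ k)}\Theta(u,x)\d u\d x+O\bigl(P^{1+\ve}T^{-1}\bigr).
\end{equation}

Let $\alpha=a/q+\tau P^{-d}$ with $q\leq Q$ and $|\tau|\leq Q$. We apply \eqref{model} to the variables of $S(\alpha)$ one at a time, with $k=\operatorname{lcm}(q,M)\leq Q^2\leq T$. At each step at most $q$ classes modulo $k$ occur. The function $e(\tau P^{-d}F)$ has total variation $O(HQ)$ in the variable being replaced. The other variables have total mass $O(P^{n-1})$, by Chebyshev's bound and \eqref{Theta}. Partial summation therefore gives
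$$
S(a/q+\tau P^{-d})=P^n\widehat\Psi_2(a/q,\tau)+O\bigl(HQ^2T^{-1}P^{n+\ve}\bigr).
$$
The arcs in $\fM(Q)$ are disjoint and have total measure $O(Q^3P^{-d})$. Since $T=Q^6$, Lemma~\ref{l:tail} yields
$$
\int_{\fM(Q)}S(\alpha)\d\alpha=\cI(\Psi_2)P^{n-d}+O\bigl(H^2P^{n-d+\ve}Q^{-\varrho/5}\bigr).
$$
We have $Q^{\varrho/5}=P^{\vartheta/(120d^2)}$, so this and \eqref{minor} prove \eqref{explicit}.

By \eqref{Theta} we have $\Psi_2\gg P^{-\ve}\Psi_1\geq0$ pointwise. The first part of \eqref{compare} thus follows from \eqref{positive}. Clearly $\widehat\Psi_0-\widehat\Psi_1\ll P^{-1/2}$, so Lemma~\ref{l:tail} gives
$$
\cI(\Psi_0)-\cI(\Psi_1)\ll Q^3P^{-1/2}+H^2Q^{-\varrho/5}\ll H^2P^{-\delta}.
$$
Finally, $0\leq\fc\ll H^2$ by \eqref{positive} and Lemma~\ref{l:tail} with $R=1$.
\end{proof}

\begin{remark}
\normalfont
It is shown in the recent preprint \cite{QRH} that no Dirichlet $L$-function vanishes for $\Re s>7/8$. None of our theorems uses this. It gives $\Theta=1+O(P^{-1/40})$ in \eqref{Theta}, since $|\mathcal Z|\ll T^3\log T$. By \eqref{positive}, Theorem~\ref{t:explicit} then becomes
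$$
N^*(P)=\fc P^{n-d}+O\bigl(\|F\|^2P^{n-d-\delta}\bigr).
$$
\end{remark}

\section{The local densities}

In this section we assume the hypotheses of Theorem~\ref{t:main}. We may suppose that $0\leq b_i<M$ for all $i$. Let $\mathbf f$ be the integer vector consisting of $M$, $\bb$ and the coefficients of $F$. The following lemma is proved in Appendix~\ref{A}. The valuation of a vector means the least valuation of a coordinate.

\begin{lemma}\label{l:padic}
There are a constant $C_3$ and a finite set $\mathcal G$ of integer polynomials, depending only on $n$ and $d$, with the following property. If $p$ is a prime and $F$ has a nonsingular zero in $(\ZZ_p^\times)^n\cap(\bb+M\ZZ_p^n)$, then it has such a zero $\x$ with
$$
v_p(\nabla F(\x))\leq C_3\Bigl(1+\sum_{g\in\mathcal G,\ g(\mathbf f)\neq0}v_p(g(\mathbf f))\Bigr).
$$
\end{lemma}

\begin{proposition}\label{p:local}
We have $\fc\geq(2MH)^{-C_4}$ for some $C_4=C_4(n,d)$.
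\end{proposition}

\begin{proof}
By \eqref{positive},
$$
\fc=\lim_{N\to\infty}\ \prod_{p\leq N}\sigma_p(v_p(N!))\ \int_\cB\Phi_N(F(\bt))\d\bt.
$$
Here $\sigma_p(k)$ is $p^k$ times the probability that a random $\uu\in(\ZZ_p^\times)^n$ lies in $\bb+M\ZZ_p^n$ and satisfies $p^k\mid F(\uu)$. We bound $\sigma_p(k)$ from below, uniformly in $k\geq1$, and then treat the integral.

\emph{Good primes.} By upper semicontinuity of fibre dimension, the forms with $B<10d2^d$ make up a closed subset of the affine space of coefficients over $\ZZ$. This subset is defined by finitely many integer polynomials, which we add to $\mathcal G$. At least one of them is nonzero at $F$. Put
$$
\Delta=M\prod_{g\in\mathcal G,\ g(\mathbf f)\neq0}|g(\mathbf f)|\leq(2MH)^{O(1)}.
$$
If $p\nmid\Delta$, then the reduction of $F$ modulo $p$ still satisfies \eqref{rank}. Suppose also that $p>d$ and $p\nmid a$. For a form $G$ of degree $d$ in $m$ variables over $\FF_p$, Weyl differencing and the dimension count in the proof of Lemma~\ref{l:birch} give
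$$
\sum_{\x\in\FF_p^m}e(aG(\x)/p)\ll p^{m-B(G)/2^{d-1}}.
$$
Now use inclusion--exclusion over the set of vanishing coordinates. We apply this bound and Lemma~\ref{l:rank} when at most two coordinates vanish, and the trivial bound otherwise. It follows that the sum of $e(aF(\x)/p)$ over $(\FF_p^\times)^n$ is $O(p^{n-3})$. There are $O(p^{n-3})$ singular points, so $F$ has $(p-1)^n/p+O(p^{n-3})$ nonsingular zeros in $(\FF_p^\times)^n$. By Hensel's lemma, $\sigma_p(k)\geq1-O(p^{-2})$. Hence there is $p_0=p_0(n,d)$ such that the primes $p>p_0$ not dividing $\Delta$ contribute a factor of at least $1/2$.

\emph{The remaining primes.} Take $\x$ as in Lemma~\ref{l:padic}, with $v_p(\nabla F(\x))=v_p(\partial_1F(\x))=\mu$, say. Put $m=v_p(M)$ and $l=2\mu+m+1$. Whenever $u_j\equiv x_j\pmod{p^l}$ for all $j\geq2$, Hensel's lemma provides $u_1\equiv x_1\pmod{p^{m+1}}$ with $F(\uu)=0$. We may alter $u_1$ by any multiple of $p^{k+m}$ without leaving the set in the definition of $\sigma_p(k)$. Thus $\sigma_p(k)\geq p^{-nl}$. Since $l\ll1+v_p(\Delta)$, the primes with $p\leq p_0$ or $p\mid\Delta$ contribute a factor of at least $(2\Delta)^{-O(1)}$.

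\emph{The real place.} Consider the set of $\eta>0$ for which there is a real zero $\bt$ of $F$ with
$$
|\nabla F(\bt)|_\infty\geq\eta\qquad\text{and}\qquad\bt+[-\eta,\eta]^n\subseteq\cB.
$$
It is an interval with endpoints $0$ and $\eta_0$, where $0<\eta_0\leq1/2$. By the Tarski--Seidenberg theorem, it is described by sign conditions on finitely many fixed integer polynomials in $\eta$, $\mathbf f$ and the endpoints of $M\cB$. So $\eta_0$ is a root of a nonzero integer polynomial with coefficients at most $(2MH)^{O(1)}$. This gives $\eta_0\geq(2MH)^{-O(1)}$.

Take $\eta=\eta_0/2$ and a corresponding zero $\bt$, with $|\partial_1F(\bt)|\geq\eta$, say. Let $r=c\eta/H$, where $c=c(n,d)>0$ is small. On the cube of radius $r$ about $\bt$ we have $\eta/2\leq|\partial_1F|\ll H$. Fix the last $n-1$ coordinates within $r^2$ of those of $\bt$. As the first coordinate runs over $[t_1-r,t_1+r]$, the form $F$ is monotone and its values cover $[-\eta r/4,\eta r/4]$. Since $\Phi_N$ is an approximate identity,
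$$
\liminf_{N\to\infty}\int_\cB\Phi_N(F(\bt))\d\bt\gg r^{2(n-1)}H^{-1}\geq(2MH)^{-O(1)}.
$$
The three estimates together prove the proposition.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:main} and~\ref{t:global}]
We have $\fc>0$ by Proposition~\ref{p:local}. If $P\geq M^{1/\delta}$ is large, then Theorem~\ref{t:explicit} with $\ve=\delta/2$ gives
$$
P^{d-n}N^*(P)\geq c\,\fc P^{-\delta/2}-O\bigl(H^2P^{-\delta}\bigr)
$$
for some $c=c(n,d)>0$. The right-hand side is positive once $P^{\delta/2}$ exceeds a large multiple of $H^2/\fc$. This proves Theorem~\ref{t:global} with $C_0=242/\vartheta$. Theorem~\ref{t:main} follows on inserting the bound of Proposition~\ref{p:local}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lower}]
Write $d=2k$. We use the local theory of the Waring--Goldbach problem \cite[Chapter~VIII]{hua}: there is $K=K(d)\in\NN$ such that, for $s\geq4d$, every integer congruent to $s$ modulo $K$ is a sum of $s$ $d$-th powers of units in every $\ZZ_p$. Fix a multiple $s\geq10d2^d$ of $K$, and let $m=n-s-1\geq2$. For an integer $Z\geq16$, put
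$$
G=x_0^{d-2}(Zx_1-x_0)^2+\sum_{i=1}^{m-1}\bigl(x_0^{k-1}x_{i+1}-x_i^k\bigr)^2+x_0^{d-4}x_m^3(Zx_m-x_0)
$$
and $F=KG+y_1^d+\cdots+y_s^d$. Then $\|F\|\ll Z^2$, and $B(F)\geq s$ by Lemma~\ref{l:rank}. Taking all $x_i=1$ gives a nonsingular zero in units of $\ZZ_p$ for every $p$. At the point with $x_0=1$, $x_1=1/Z$ and $x_{i+1}=x_i^k$ we have $G<0$. After scaling, this gives a nonsingular real zero in $(0,1)^n$.

Now take any zero of $F$ in positive integers, and put $\xi_i=x_i/x_0$. Since $G<0$, we have $\xi_m<1/Z\leq1/16$, and also
$$
\xi_1<2/Z,\qquad\xi_{i+1}<\xi_i^k+\xi_m^{3/2}\leq\xi_i^k+\xi_m/4\quad(1\leq i<m).
$$
Put $Y_i=\max\{(4/Z)^{k^{i-1}},\xi_m\}$, so that $Y_i^k\leq Y_{i+1}$. By induction, $\xi_i\leq Y_i/2$ for $1\leq i\leq m$. For $i=m$ this forces $\xi_m\leq(4/Z)^{k^{m-1}}$, and so $x_0\geq(Z/4)^{k^{m-1}}$. Letting $Z\to\infty$, we find that $C(n,d)\geq\frac12k^{n-s-2}$.
\end{proof}

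\appendix
\section{Proof of Lemma~\ref{l:padic}}\label{A}

We use the ultraproduct method for uniform approximation theorems, as in \cite{BDLD}. For the facts about henselian fields, see \cite{EP}. Call a point $\x$ over a valued field \emph{admissible} if $v(x_i)=0$ and $v(x_i-b_i)\geq v(M)$ for all $i$. This is an open condition.

Enumerate all integer polynomials in the entries of $\mathbf f$ as $g_1,g_2,\ldots$, and suppose that the lemma is false. Then for each $j$ there are a prime $p_j$ and data $\mathbf f_j$ such that $F_j$ has a nonsingular admissible zero over $\QQ_{p_j}$, but every admissible zero satisfies
\begin{equation}\label{counter}
v_{p_j}(\nabla F_j(\x))>j\Bigl(1+\sum_{i\leq j,\ g_i(\mathbf f_j)\neq0}v_{p_j}(g_i(\mathbf f_j))\Bigr).
\end{equation}
Let $(\KK,v)$ be a nonprincipal ultraproduct of the fields $\QQ_{p_j}$. It is henselian of characteristic zero. Let $\mathbf f=(M,\bb,F)$ now denote the limit of the $\mathbf f_j$, and put $k_0=\QQ(\mathbf f)\subseteq\KK$. Let $\mathcal C$ be the smallest convex subgroup of the value group containing $1$ and $v(k_0^\times)$. By \L o\'s's theorem, $F$ has a nonsingular admissible zero $\x\in\KK^n$. By \eqref{counter}, no admissible zero $\x'\in\KK^n$ has $v(\nabla F(\x'))\in\mathcal C$. We shall construct such an $\x'$.

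Let $\cO$ be the valuation ring of the coarsening of $v$ by $\mathcal C$. It is henselian and contains $k_0$. Its residue field $k\supseteq k_0$ carries an induced henselian valuation with value group $\mathcal C\neq0$. A point of $\cO^n$ is admissible if and only if its reduction in $k^n$ is admissible.

Let $X\subseteq\mathbb A^n_{k_0}$ be the irreducible component of $F=0$ on which $\x$ lies. Then $\x$ is a smooth point of $X$, and $\nabla F$ does not vanish identically on $X$. By Hironaka's theorem~\cite{hironaka}, there is a proper birational morphism $\pi:\widetilde X\to X$ over $k_0$, with $\widetilde X$ smooth, which is an isomorphism over the smooth locus. Thus $\x\in X(\cO)$ lifts to $\widetilde X(\KK)$. By properness, the lift belongs to $\widetilde X(\cO)$. Its reduction is a point $\widetilde y\in\widetilde X(k)$ such that $\pi(\widetilde y)$ is admissible.

The component of $\widetilde X_k$ through $\widetilde y$ is smooth and dominates $X$, so $\nabla F\circ\pi$ does not vanish identically on it. By the implicit function theorem over the henselian field $k$, every neighbourhood of $\widetilde y$ in the valuation topology is Zariski dense in this component. Hence there is an admissible $\y\in X(k)$ with $\nabla F(\y)\neq\mathbf 0$. Hensel's lemma for $\cO$ lifts $\y$ to a zero $\x'\in\cO^n$ of $F$. This zero is admissible, and some partial derivative of $F$ at $\x'$ is a unit of $\cO$. Therefore $v(\nabla F(\x'))\in\mathcal C$, which is the desired contradiction. \qed

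\end{document}
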